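\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{mainres}{Theorem}
\renewcommand{\themainres}{\Alph{mainres}}
\newtheorem{maincor}[mainres]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Kn}{\mathbf{K}_{1,n}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dvg}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

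\title[Rigidity at every mass for liquid drop models]{Rigidity at every mass for liquid drop models with kernels of finite first moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize $P(E)-\gamma P_\eps(E)$ at fixed volume in $\R^n$, where $P_\eps$ is a nonlocal perimeter with a radial kernel, normalized so that $P_\eps\to P$ as $\eps\to0$. Minimizers were known to be balls when $\gamma<1$, $\eps$ is small, and the kernel satisfies regularity and decay conditions. We prove that for $n\geq3$ balls are the only minimizers for every $\eps>0$, every $\gamma\leq1$ and every nonnegative radial kernel with finite first moment. This range of $\gamma$ cannot be enlarged. In the plane we obtain, for the same kernels, an explicit threshold on $\eps$. When the third moment is finite it has the optimal order $(1-\gamma)^{1/2}$.

Both results come from one inequality: among sets of given perimeter, the ball maximizes every radial nonlocal perimeter. For fractional perimeters this solves a problem of Maz'ya which was open in dimensions $n\geq4$.
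\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$. A nonnegative radial kernel $K$ on $\R^n$ defines the nonlocal perimeter
\[
P_K(E)\coloneqq 2\iint_{E\times(\R^n\setminus E)}K(x-y)\dd x\dd y .
\]
We fix such a kernel $G$, with finite first moment, and write $G_\eps(z)\coloneqq\eps^{-(n+1)}G(z/\eps)$. For $\gamma,\eps>0$ we consider the problem
\begin{equation}\label{pb}\tag{$\mathcal{P}_{\gamma,\eps}$}
\min\Big\{\calF_{\gamma,\eps}(E)\coloneqq P(E)-\gamma P_{G_\eps}(E)~:~|E|=|B_1|\Big\}
\end{equation}
among sets of finite perimeter. With the normalization \ref{H2} below, $P_{G_\eps}(E)\to P(E)$ as $\eps\to0$. The two terms therefore have the same size and opposite signs, and they cancel to leading order in the critical case $\gamma=1$.

When $G$ is integrable, the dilation $F=E/\eps$ turns \eqref{pb}, up to a factor and an additive constant, into the liquid drop problem
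\begin{equation}\label{gamow}\tag{$\mathcal{G}_m$}
\min\Big\{P(F)+\iint_{F\times F}W(x-y)\dd x\dd y~:~|F|=m\Big\},
\end{equation}
with $W=2\gamma G$ and $m=\eps^{-n}|B_1|$. Small values of $\eps$ thus correspond to large masses. Gamow's original model has $n=3$ and the Coulomb kernel, whose first moment is infinite. There, minimizers are balls up to a critical mass and do not exist beyond it, as Chodosh and Gianocca \cite{CG} recently proved; see \cite{KM,CR} for earlier results.

For kernels with finite first moment and $\gamma<1$, Pegon \cite{Peg} showed that minimizers exist for small $\eps$ and converge to the ball. Merlet and Pegon \cite{MP} proved that in the plane they are exactly disks for small $\eps$, provided that $G$ is weakly differentiable, $|z|^2\nabla G$ is integrable and $\nabla G$ decays at infinity. Goldman, Merlet and Pegon \cite{GMP} extended this to every dimension by a uniform regularity theory. They assume in addition a bound on $G$ near the origin and a finite moment of some order larger than $n$. Both results require $\gamma<1$ and $\eps$ below a threshold which is not explicit.

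Less is known at intermediate masses and near $\gamma=1$. Existence for general kernels is studied by Cheng, Daneri and Runa \cite{CDR}. For the Yukawa kernel in $\R^3$, Bronsard, DeMason and Topaloglu \cite{BDT} proved that at every mass minimizers exist if $\gamma<1$, and that the ball is a \emph{local} minimizer if $\gamma\leq1$. For weaker screening, Bronsard, Merlet and Pegon \cite{BMP} found minimizers which are not balls. For the planar Yukawa kernel with $1-\gamma$ of order $\eps^2$, Muratov, Novaga and Simon \cite{MNS} derived a $\Gamma$-limit whose minimizers are disks or annuli.

In this paper we determine the global minimizers for all masses when $n\geq3$ and $\gamma\leq1$. Our only assumptions on $G$ are the following.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $G$ is measurable, nonnegative and radial.
\item\label{H2} $\displaystyle\Kn\int_{\R^n}|z|G(z)\dd z=1$, where $\displaystyle\Kn\coloneqq\fint_{\Sph}|\sigma_1|\dd\sigma=\frac{2\omega_{n-1}}{n\omega_n}$.
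\end{enumerate}
Uniqueness is always understood up to translations and negligible sets.

\begin{mainres}[Minimality of the unit ball]\label{thmA}
Let $G$ satisfy \ref{H1} and \ref{H2}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $n\geq3$, the unit ball is the unique minimizer of \eqref{pb} for every $\gamma\in(0,1]$ and every $\eps>0$.
\item If $n=2$, the unit disk is the unique minimizer of \eqref{pb} whenever
\[
\gamma\,\Theta(\eps)\leq1,\qquad\text{where}\quad
\Theta(\eps)\coloneqq\frac{4}{\pi\eps}\int_{B_{2/\eps}}G(z)\arcsin\frac{\eps|z|}{2}\dd z .
\]
This holds for all $\eps$ if $\gamma\leq2/\pi$, and for all small $\eps$ if $\gamma<1$. If $M\coloneqq\frac2\pi\int_{\R^2}|z|^3G(z)\dd z$ is finite, it holds as soon as $M\eps^2\leq7(1-\gamma)/\gamma$.
\end{enumerate}
\end{mainres}

The range of $\gamma$ in (i) and the order of the last threshold in (ii) are optimal.

\begin{mainres}[Sharpness]\label{thmB}
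Let $G$ satisfy \ref{H1} and \ref{H2}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $n\geq2$ and $\gamma>1$, the unit ball does not minimize \eqref{pb} for small $\eps$.
\item If $n=2$ and $M<\infty$, there is $\eps_1=\eps_1(G)>0$ such that the unit disk does not minimize \eqref{pb} when $\gamma\in(0,1]$, $\eps<\eps_1$ and $M\eps^2\geq384(1-\gamma)/\gamma$.
\end{enumerate}
\end{mainres}

Part (i) is immediate from the convergence of $P_{G_\eps}$ to $P$. Part (ii) uses annuli, as suggested by \cite{MNS}. We do not determine the exact planar threshold.

For \eqref{gamow} we obtain a criterion which needs no decay of the kernel. Set
\begin{equation}\label{theta}
\theta_2(t)\coloneqq\frac{\arcsin t}{t},\qquad \theta_n(t)\coloneqq1\quad(n\geq3),\qquad 0<t<1 .
\end{equation}

\begin{maincor}\label{corC}
Let $W$ be nonnegative, radial and locally integrable, and let $R>0$. If
\[
\frac{\Kn}{2}\int_{B_{2R}}|z|\,W(z)\,\theta_n\Big(\frac{|z|}{2R}\Big)\dd z\leq1,
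\]
then $B_R$ is the unique minimizer of \eqref{gamow} with $m=|B_R|$.
\end{maincor}

For the Yukawa kernel $W(z)=e^{-\mu|z|}/|z|$ in $\R^3$ we have $\frac14\int|z|W=2\pi/\mu^3$. Hence balls are the minimizers at every mass if and only if $\mu\geq(2\pi)^{1/3}$, which is the range of local minimality at every mass found in \cite{BDT}. For $W(z)=1/(2|z|)$ in $\R^3$ the criterion reads $m\leq1$. This is the range of \cite{CR}, and it is smaller than the sharp one of \cite{CG}. The preprints \cite{X1,X2}, which we know only by their titles, concern particular kernels and may overlap with such special cases.

\medskip
The proof of Theorem~\ref{thmA} goes through three statements. We work at one length scale at a time, with the quantity
\[
L_r(E)\coloneqq\fint_{\Sph}|E\setminus(E+r\sigma)|\dd\sigma,\qquad r>0 .
\]
For every nonnegative radial kernel $K$, Tonelli's theorem gives
\begin{equation}\label{PKL}
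P_K(E)=2\int_{\R^n}K(z)L_{|z|}(E)\dd z .
\end{equation}
The main step compares $E$ with the ball of the same \emph{perimeter}.

\begin{mainthm}[Balls maximize nonlocal perimeters at fixed perimeter]\label{thm1}
Let $n\geq2$, and let $E\subseteq\R^n$ satisfy $|E|<\infty$ and $P(E)=P(B_R)$ for some $R>0$. Then
\[
L_r(E)\leq L_r(B_R)\qquad\text{for every }r>0 .
\]
Consequently $P_K(E)\leq P_K(B_R)$ for every nonnegative radial kernel $K$.
\end{mainthm}

For $K(z)=|z|^{-n-s}$ this inequality was conjectured by Di Castro, Novaga, Ruffini and Valdinoci \cite{DNRV}, and the best constant is the subject of \cite[Problem~1]{Maz}. That case was proved for $n=2$ by Frank and Ivanisvili \cite{FI} and by Lin, Yang, Yang, Yuan and Zhang \cite{LYYYZ}, and for $n=3$ by Fan, Li and Zhang \cite{FLZ}, who list $n\geq4$ as open. Corollary~\ref{cor:frac} settles it in all dimensions.

To prove Theorem~\ref{thm1} we take a set which violates it as much as possible, for a smoothed version of $L_1$. Its Euler--Lagrange equation says that its mean curvature is proportional to a nonlocal mean curvature. Its stationarity under dilations, together with a rearrangement on spheres centered on the boundary, bounds the mean square of this nonlocal curvature from above. For $n\geq3$ the bound contradicts the next inequality, in which $\kappa$ is the average of the principal curvatures. For $n=2$ it contradicts the bound $\int|\kappa|\geq2\pi$ for closed curves.

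\begin{mainthm}[Spheres minimize the mean square curvature at fixed area]\label{thm2}
Let $n\geq3$ and let $\Sigma\subseteq\R^n$ be a bounded, smooth, embedded, oriented hypersurface with $\calH^{n-1}(\Sigma)=P(B_R)$ for some $R>0$. Assume that $Z\coloneqq\overline\Sigma\setminus\Sigma$ satisfies $\calH^{n-2}(Z)=0$, and that there are $C,r_0>0$ with $\calH^{n-1}(\Sigma\cap B_r(x))\leq Cr^{n-1}$ for all $x\in Z$ and $r<r_0$. Then
\[
\fint_\Sigma\kappa^2\dd\calH^{n-1}\geq\frac1{R^2}.
\]
\end{mainthm}

For closed surfaces in $\R^3$ this is Willmore's inequality. In higher dimensions, Almgren \cite{Alm} proved the analogous bound for $\sup\kappa^2$, and Agostiniani and Mazzieri \cite{AM} proved a bound for $\int\kappa^2$ in terms of capacity. Our proof is the Alexandrov--Bakelman--Pucci argument of Cabr\'e \cite{Cab}, in the form devised by Brendle for submanifolds \cite{Bre1,Bre2}. Only the right-hand side of the Neumann problem and the resulting one-variable estimate are specific to our setting. A preprint on a sharp $L^2$ Michael--Simon inequality is cited in \cite{Men}; we have not seen it, and it may contain the smooth case of Theorem~\ref{thm2}.

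Other ideas in this scheme also have precedents. Deducing an isoperimetric inequality from a curvature bound on an extremal set goes back to Almgren \cite{Alm} and Kleiner \cite{Kle}, and extremal sets are used for the planar fractional problem in \cite{FI}. The Euler--Lagrange equation, a dilation identity and a sharp curvature inequality are combined for the Coulomb kernel in \cite{CR,CG}. Our rearrangement on spheres refines the comparison with the tangent half-space made in \cite{MNS,BDT}.

The last step passes from fixed perimeter to fixed volume. It rests on an explicit computation for balls.

\begin{mainthm}[Comparison at fixed volume]\label{thm3}
Let $n\geq2$, let $K$ be a nonnegative radial kernel with finite first moment, and set
\[
\Theta_K\coloneqq\Kn\int_{B_2}|z|\,K(z)\,\theta_n\Big(\frac{|z|}{2}\Big)\dd z .
\]
Every set of finite perimeter $E$ with $|E|=|B_1|$ satisfies
\begin{equation}\label{fixedvol}
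P_K(E)-P_K(B_1)\leq\Theta_K\big(P(E)-P(B_1)\big).
\end{equation}
If $\Theta_K>0$, equality holds only for balls.
\end{mainthm}

We close with a comparison of the planar thresholds. If $G(z)=O(|z|^{-3-b})$ at infinity, the one obtained in \cite{MP} has order $(1-\gamma)^{\max(5/2,\,1/2+1/b)}$ as $\gamma\to1$. By \eqref{Thetabound} below, Theorem~\ref{thmA} gives the order $(1-\gamma)^{\max(1/2,\,1/b)}$ for $b\neq2$, without any regularity of $G$.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the properties of $L_r$ that we need. Theorem~\ref{thm2} is proved in Section~\ref{sec:curv} and Theorem~\ref{thm1} in Section~\ref{sec:perim}. Section~\ref{sec:min} contains the proofs of Theorems~\ref{thm3}, \ref{thmA}, \ref{thmB} and Corollary~\ref{corC}. An elementary inequality is postponed to the appendix.

\subsection*{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\omega_k$ for the volume of the unit ball of $\R^k$. Averages are denoted by $\fint$. Integrals over hypersurfaces are taken with respect to $\calH^{n-1}$, which we often omit. All sets are Borel. The class $\calS$ consists of the sets $E$ with $0<|E|<\infty$ and $P(E)<\infty$. For such a set, $\partial^*E$ is the reduced boundary and $\nu_E$ the outer unit normal; see \cite{Mag}. On a hypersurface with unit normal $\nu$ we let $A=D\nu$ and $\kappa=\operatorname{tr}A/(n-1)$, so that $\kappa=1/R$ on $\partial B_R$.

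\section{Preliminaries}\label{sec:prelim}

For $E\in\calS$, $x\in\partial^*E$ and $r>0$ we set
\[
h_r(x)\coloneqq1-2\fint_{\Sph}\ind_E(x+r\sigma)\dd\sigma,\qquad
f_r(x)\coloneqq-\fint_{\Sph}\big(\sigma\cdot\nu_E(x)\big)\ind_E(x+r\sigma)\dd\sigma .
\]
The function $h_r$ takes values in $[-1,1]$ and is a nonlocal mean curvature at scale $r$. The function $f_r$ gives the derivative of $L_r$ in $r$; compare \cite[Lemma~3.5]{Peg}.

\begin{lem}\label{lem:basic}
Let $E,F$ have finite volume and finite perimeter, and let $r,\lambda>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $r\mapsto L_r(E)$ is Lipschitz, and $\partial_rL_r(E)=\int_{\partial^*E}f_r$ for almost every $r$.
\item $L_r(E)\leq|E|$, $\ L_r(E)\leq\frac12\Kn\,rP(E)$, and $L_r(\lambda E)=\lambda^nL_{r/\lambda}(E)$.
\item $L_r(E\cup F)\leq L_r(E)+L_r(F)$ and $|L_r(E)-L_r(F)|\leq|E\triangle F|$.
\end{enumerate}
\end{lem}

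\begin{proof}
The function $v(z)\coloneqq|E\setminus(E+z)|=|E|-(\ind_E*\ind_{-E})(z)$ is continuous. Its distributional gradient is
\[
\nabla v(z)=\int_{\partial^*E}\ind_E(x-z)\,\nu_E(x)\dd\calH^{n-1}(x),
\]
which is bounded by $P(E)$. So $v$ is Lipschitz, and for almost every $r$ we have $\partial_rL_r(E)=\fint\sigma\cdot\nabla v(r\sigma)\dd\sigma$. Replacing $\sigma$ by $-\sigma$ gives (i).

Since $f_r\leq\Kn/2$ and $v(0)=0$, the second bound in (ii) follows from (i). The rest of (ii) and the subadditivity in (iii) are clear from the definition. The last bound follows from $2v(z)=\|\ind_E-\ind_{E+z}\|_{L^1}$ and the triangle inequality.
\end{proof}

If $\sigma$ is uniformly distributed on $\Sph$, its first coordinate has density
\[
w(\tau)\coloneqq\frac{n-1}{2}\,\Kn\,(1-\tau^2)^{\frac{n-3}{2}},\qquad-1<\tau<1 .
\]
For $t\in[-1,1]$ we define
\[
\alpha(t)\coloneqq2\int_0^tw(\tau)\dd\tau,\qquad
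\beta(t)\coloneqq\int_t^1\tau w(\tau)\dd\tau=\frac{\Kn}{2}(1-t^2)^{\frac{n-1}{2}} .
\]
The function $\alpha$ is an odd increasing homeomorphism of $[-1,1]$. We set $\psi\coloneqq\beta\circ\alpha^{-1}$. For $n=3$ we have $\alpha(t)=t$ and $\psi(h)=(1-h^2)/4$.

\begin{lem}\label{lem:cap}
The function $\psi$ is nonnegative, even and concave on $[-1,1]$, and nonincreasing on $[0,1]$. If $n\geq3$, then $s\mapsto\psi(\sqrt s)$ is concave on $[0,1]$. Moreover, for $E\in\calS$,
\begin{equation}\label{cap}
f_r(x)\leq\psi\big(h_r(x)\big)\qquad\text{for all }x\in\partial^*E\text{ and }r>0 .
\end{equation}
\end{lem}

\begin{proof}
We have $\psi'(\alpha(t))=\beta'(t)/\alpha'(t)=-t/2$, which gives the first assertions. The derivative of $s\mapsto\psi(\sqrt s)$ at $s=\alpha(t)^2$, $t\in(0,1)$, is $-t/(4\alpha(t))$. If $n\geq3$, then $\alpha$ is concave on $[0,1]$ with $\alpha(0)=0$, so this derivative is nonincreasing.

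For \eqref{cap}, put $e\coloneqq-\nu_E(x)$ and $t\coloneqq\alpha^{-1}(h_r(x))$. The set $U\coloneqq\{\sigma:x+r\sigma\in E\}$ and the cap $V\coloneqq\{\sigma:\sigma\cdot e>t\}$ both have normalized measure $(1-\alpha(t))/2$. Averaging the inequality $(\sigma\cdot e-t)(\ind_U-\ind_V)\leq0$ over $\Sph$ yields $f_r(x)\leq\fint(\sigma\cdot e)\ind_V=\beta(t)$.
\end{proof}

We now compute $L_r$ on balls. A line parallel to $\sigma$ which meets $B_R$ in a chord of length $l$ meets $B_R\setminus(B_R+r\sigma)$ in a set of length $\min(r,l)$. The lines with $l>s$ fill a cross-section of measure $\omega_{n-1}(R^2-s^2/4)_+^{(n-1)/2}$. Hence
\begin{equation}\label{ball}
L_r(B_R)=\omega_{n-1}\int_0^r\Big(R^2-\frac{s^2}{4}\Big)_+^{\frac{n-1}{2}}\dd s
=\frac{\Kn}{2}P(B_R)\int_0^r\Big(1-\frac{s^2}{4R^2}\Big)_+^{\frac{n-1}{2}}\dd s .
\end{equation}
In particular, $L_r(B_R)/P(B_R)$ is nondecreasing in $R$ and tends to $\frac12\Kn r$ as $R\to\infty$. For $r\geq2R$ we have $L_r(B_R)=|B_R|$. For $r<2R$, differentiation gives
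\begin{equation}\label{ballder}
\partial_RL_r(B_R)=P(B_R)\,\alpha\Big(\frac r{2R}\Big),\qquad
\partial_rL_r(B_R)=P(B_R)\,\beta\Big(\frac r{2R}\Big).
\end{equation}

Finally, we recall the regularity theorem for almost-minimizers of the perimeter \cite[Theorems~21.8, 21.11 and~28.1]{Mag}. The compactness of $\partial E$ comes from the density estimates and the finiteness of $|E|$.

\begin{thm}\label{thm:reg}
Let $E\in\calS$ and $\Lambda\geq0$ satisfy $P(E)\leq P(F)+\Lambda|E\triangle F|$ for all $F\in\calS$. After a modification of $E$ on a negligible set, the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial E$ is compact, and $\partial^*E$ is a $C^{1,1/4}$ hypersurface which is open and dense in $\partial E$.
\item $\partial E\setminus\partial^*E$ is empty if $n\leq7$. In general it is $\calH^s$-negligible for every $s>n-8$.
\item There are $C,r_0>0$ such that $\calH^{n-1}(\partial^*E\cap B_r(x))\leq Cr^{n-1}$ for $x\in\partial E$ and $r<r_0$.
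\end{enumerate}
\end{thm}

\section{Spheres minimize the mean square curvature at fixed area}\label{sec:curv}

In this section $n\geq3$ and $c\coloneqq(n-1)/(2n)$. We first prove an inequality for hypersurfaces with boundary, which will let us cut out the singular set.

\begin{lem}\label{lem:abp}
Let $N\subseteq\R^n$ be a compact, smooth, oriented hypersurface with smooth, possibly empty, boundary. If $\calH^{n-1}(N)<n\omega_n$, then
\begin{equation}\label{abp}
(n-1)\,c\int_N(1-\kappa^2)\leq\calH^{n-2}(\partial N).
\end{equation}
\end{lem}

\begin{proof}
Both sides are additive over connected components, so we may take $N$ connected. Suppose that \eqref{abp} fails. Then there is a constant $s>0$ such that
\[
(n-1)\int_N\big(c(1-\kappa^2)-s\big)=\calH^{n-2}(\partial N).
\]
This is the compatibility condition for the Neumann problem
\[
\Delta_Nu=(n-1)\big(c(1-\kappa^2)-s\big)\ \text{ in }N,\qquad\partial_\eta u=1\ \text{ on }\partial N,
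\]
where $\eta$ is the outer unit conormal. Let $u\in C^\infty(N)$ be a solution, and define
\[
\Phi(x,\tau)\coloneqq\nabla_Nu(x)+\tau\nu(x),\qquad
\Omega\coloneqq\big\{(x,\tau)\in(N\setminus\partial N)\times(-1,1):D_N^2u(x)+\tau A(x)\geq0\big\}.
\]

\emph{Step 1. We have $B_1\subseteq\Phi(\Omega)$.} Given $\xi\in B_1$, let $x$ minimize $y\mapsto u(y)-\xi\cdot y$ on $N$. On $\partial N$ the outer conormal derivative of this function is $1-\xi\cdot\eta>0$, so $x\notin\partial N$. The first order condition gives $\xi=\Phi(x,\tau)$ with $\tau=\xi\cdot\nu(x)\in(-1,1)$. The Hessian of $y\mapsto\xi\cdot y$ on $N$ at $x$ is $-\tau A(x)$, so the second order condition gives $(x,\tau)\in\Omega$.

\emph{Step 2. Estimate of the Jacobian.} We have $\partial_\tau\Phi=\nu$. For a tangent vector $e$, the tangential part of $\partial_e\Phi$ is $(D_N^2u+\tau A)e$. On $\Omega$ the Jacobian of $\Phi$ therefore equals $\det(D_N^2u+\tau A)$. By the inequality of arithmetic and geometric means, it is at most
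\[
\Big(\frac{\Delta_Nu}{n-1}+\tau\kappa\Big)^{n-1}\leq\big(c(1-\kappa^2)+\tau\kappa\big)_+^{n-1}.
\]

The area formula and Lemma~\ref{lem:onevar} now give
\[
\omega_n\leq\int_N\int_{-1}^1\big(c(1-\kappa^2)+\tau\kappa\big)_+^{n-1}\dd\tau\dd\calH^{n-1}\leq\frac{\calH^{n-1}(N)}{n},
\]
which contradicts the assumption on the area of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
An embedded hypersurface is locally closed, so $Z$ is compact. Let $0<\delta<\min(1,r_0/2)$. Cover $Z$ by finitely many balls $B_{r_i}(x_i)$ with $x_i\in Z$, $r_i<\delta$ and $\sum_ir_i^{n-2}<\delta$. Choose smooth functions $\chi_i:\R^n\to[0,1]$ which vanish on $B_{r_i}(x_i)$, equal $1$ outside $B_{2r_i}(x_i)$, and satisfy $|\nabla\chi_i|\leq2/r_i$. Let $\chi\coloneqq\prod_i\chi_i$, with $\chi\equiv1$ if $Z$ is empty. The density bound gives
\[
\int_\Sigma|\nabla\chi|\leq C'\delta,\qquad\calH^{n-1}(\Sigma\cap\{\chi<1\})\leq C'\delta,
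\]
with $C'$ independent of $\delta$. By the coarea formula and Sard's theorem, $\chi|_\Sigma$ has a regular value $s\in(0,1)$ with $\calH^{n-2}(\Sigma\cap\{\chi=s\})\leq2C'\delta$. The set $N_\delta\coloneqq\Sigma\cap\{\chi\geq s\}=\overline\Sigma\cap\{\chi\geq s\}$ is a compact smooth hypersurface with boundary $\Sigma\cap\{\chi=s\}$.

Let $\lambda>R$. Then $\lambda^{-1}N_\delta$ has area less than $n\omega_n$, and Lemma~\ref{lem:abp} gives
\[
\calH^{n-1}(\Sigma)-C'\delta\leq\calH^{n-1}(N_\delta)\leq\lambda^2\int_\Sigma\kappa^2+\frac{2C'\lambda\delta}{(n-1)c}.
\]
We let $\delta\to0$ and then $\lambda\to R$.
\end{proof}

\section{Balls maximize nonlocal perimeters at fixed perimeter}\label{sec:perim}

In this section, a \emph{density} is a bounded, compactly supported, nonnegative radial function $K$ with $\int K=1$. For a density $K$ and $E\in\calS$ we write
\[
L_K(E)\coloneqq\int_{\R^n}K(z)L_{|z|}(E)\dd z=|E|-\iint_{E\times E}K(x-y)\dd x\dd y,\qquad h_K\coloneqq1-2K*\ind_E .
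\]
Lemma~\ref{lem:basic}(iii) holds for $L_K$ as well, and $h_K(x)=\int K(z)h_{|z|}(x)\dd z$ for $x\in\partial^*E$.

\subsection{Regularity of extremal sets}

\begin{lem}\label{lem:EL}
Let $K$ be a density, and let $\varphi:(0,\infty)\to(0,\infty)$ be such that $\varphi(s)/s$ is nondecreasing. Assume that
\[
L_K(F)\leq\varphi(P(F))\qquad\text{for all }F\in\calS,
\]
that equality holds for some $E\in\calS$, and that $\varphi$ is differentiable at $p\coloneqq P(E)$. Then the conclusions of Theorem~\ref{thm:reg} hold for $E$. The hypersurface $\partial^*E$ is of class $C^2$, it is smooth if $K$ is smooth, and
\begin{equation}\label{EL}
(n-1)\,\varphi'(p)\,\kappa=h_K\qquad\text{on }\partial^*E .
\end{equation}
\end{lem}

\begin{proof}
If $F\in\calS$ and $P(F)\leq p$, then
\[
\varphi(p)-|E\triangle F|=L_K(E)-|E\triangle F|\leq L_K(F)\leq\varphi(P(F))\leq\frac{\varphi(p)}{p}P(F).
\]
So Theorem~\ref{thm:reg} applies with $\Lambda=p/\varphi(p)$.

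The function $h_K$ is Lipschitz, because $K$ is bounded and $P(E)<\infty$. It is smooth if $K$ is smooth. Let $X\in C_c^\infty(\R^n;\R^n)$, $E_s\coloneqq(\mathrm{Id}+sX)(E)$ and $g_s\coloneqq\ind_{E_s}-\ind_E$. Then
\[
L_K(E_s)-L_K(E)=\int_{\R^n}h_K\,g_s\dd x-\iint K(x-y)g_s(x)g_s(y)\dd x\dd y .
\]
The last term is $O(s^2)$, since $\|g_s\|_{L^1}=O(s)$. The function $s\mapsto\varphi(P(E_s))-L_K(E_s)$ has a minimum at $s=0$. The first variation formulas for the perimeter and for potential energies \cite[Chapter~17]{Mag} therefore give
\[
\varphi'(p)\int_{\partial^*E}\dvg_{\partial^*E}X=\int_{\partial^*E}h_K\,X\cdot\nu_E .
\]
Here $\varphi'(p)\geq\varphi(p)/p>0$. Thus $\partial^*E$ is locally a $C^{1,1/4}$ graph which solves weakly a prescribed mean curvature equation with Lipschitz, respectively smooth, right-hand side. Schauder theory gives the stated regularity, and \eqref{EL} follows.
\end{proof}

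\subsection{Existence of extremal sets}

Define $\ell:[0,\infty)\to[0,\infty)$ by $\ell(0)=0$ and $\ell(P(B_R))=L_1(B_R)$. By \eqref{ball}, $\ell$ is continuous, and $\ell(p)/p$ is positive and nondecreasing with limit $\Kn/2$. In particular $\ell$ is increasing and superadditive. For $p=P(B_R)$ with $R>1/2$, and $t\coloneqq1/(2R)$, we have
\begin{equation}\label{ellder}
(n-1)\,\ell'(p)=R\,\alpha(t),\qquad n\,\ell(p)-(n-1)\,p\,\ell'(p)=p\,\beta(t).
\end{equation}
This follows from \eqref{ballder} and the homogeneity relation $(R\,\partial_R+r\,\partial_r)L_r(B_R)=nL_r(B_R)$.

\begin{lem}\label{lem:exist}
Let $K$ be a density supported in $\overline{B}_1$, and assume that
\[
q\coloneqq\sup_{F\in\calS}\frac{L_K(F)}{\ell(P(F))}>1 .
\]
Then $q$ is finite and is attained by a set $E$ with $P(E)>P(B_{1/2})$.
\end{lem}

\begin{proof}
If $P(F)=P(B_R)$ with $R\leq1/2$, the isoperimetric inequality gives $L_K(F)\leq|F|\leq|B_R|=\ell(P(F))$, so the quotient is at most $1$. For any $F$, Lemma~\ref{lem:basic}(ii) bounds the quotient by $\Kn P(F)/(2\ell(P(F)))$. This bound is nonincreasing in $P(F)$ and tends to $1$ as $P(F)\to\infty$. Hence $q<\infty$, and there is a maximizing sequence $(E_k)$ with $P(E_k)\to p_\infty\in(0,\infty)$.

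The volumes $|E_k|$ are bounded, by the isoperimetric inequality. They stay away from $0$, because $|E_k|\geq L_K(E_k)\to q\,\ell(p_\infty)$. We tile $\R^n$ by unit cubes $Q$ and sum the Sobolev inequalities $|E_k\cap Q|^{(n-1)/n}\leq C\big(P(E_k;Q)+|E_k\cap Q|\big)$. This gives
\[
|E_k|\leq C\big(P(E_k)+|E_k|\big)\sup_Q|E_k\cap Q|^{1/n}.
\]
After translations and extraction of a subsequence, $E_k$ therefore converges in $L^1_{\mathrm{loc}}$ to a set $E\in\calS$ with $P(E)\leq p_\infty$.

Extracting again, we may assume that $|(E_k\triangle E)\cap B_{k+1}|\leq1/k$. Then $|E_k\cap(B_{k+1}\setminus B_k)|\to0$. By the coarea formula we can choose $R_k\in(k,k+1)$ such that $E_k'\coloneqq E_k\cap B_{R_k}$ and $E_k''\coloneqq E_k\setminus B_{R_k}$ satisfy
\[
P(E_k')+P(E_k'')\leq P(E_k)+o(1).
\]
Since $E_k'\to E$ in $L^1$, lower semicontinuity gives $\limsup P(E_k'')\leq p_\infty-P(E)$. By Lemma~\ref{lem:basic}(iii) and the definition of $q$, we have $L_K(E_k)\leq L_K(E_k')+q\,\ell(P(E_k''))$ and $L_K(E_k')\to L_K(E)$. Passing to the limit and using superadditivity,
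\[
L_K(E)\geq q\,\ell(p_\infty)-q\,\ell\big(p_\infty-P(E)\big)\geq q\,\ell(P(E)).
\]
So $E$ is a maximizer. The first line of the proof shows that $P(E)>P(B_{1/2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

We claim that every smooth density $K$ supported in $\overline B_1$ satisfies
\begin{equation}\label{claim}
L_K(F)\leq\ell(P(F))\qquad\text{for all }F\in\calS .
\end{equation}
This implies the theorem. Indeed, densities supported in $\{1-1/j\leq|z|\leq1\}$ give $L_1(F)\leq\ell(P(F))$ as $j\to\infty$, by the continuity of $r\mapsto L_r(F)$. The case of a general $r$ follows by scaling, and the statement on $P_K$ follows from \eqref{PKL}.

Suppose that \eqref{claim} fails, and let $q>1$ and $E$ be given by Lemma~\ref{lem:exist}. Write $p\coloneqq P(E)=P(B_R)$ and $t\coloneqq1/(2R)\in(0,1)$. Lemma~\ref{lem:EL} applies with $\varphi=q\ell$, so $\Sigma\coloneqq\partial^*E$ is smooth. By \eqref{EL} and \eqref{ellder},
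\begin{equation}\label{EL2}
h_K=q\,\alpha(t)\,R\,\kappa\qquad\text{on }\Sigma .
\end{equation}

\emph{Step 1. Dilations.} The function
\[
\lambda\longmapsto q\,\ell(P(\lambda E))-L_K(\lambda E)=q\,\ell(\lambda^{n-1}p)-\lambda^n\int_{\R^n}K(z)L_{|z|/\lambda}(E)\dd z
\]
is nonnegative and vanishes at $\lambda=1$. We differentiate it there, using Lemma~\ref{lem:basic}(i) and dominated convergence. Since $L_K(E)=q\,\ell(p)$, we obtain from \eqref{ellder}
\begin{equation}\label{poho}
\int_\Sigma\int_{\R^n}K(z)\,|z|\,f_{|z|}(x)\dd z\dd\calH^{n-1}(x)=q\big(n\,\ell(p)-(n-1)\,p\,\ell'(p)\big)=q\,p\,\beta(t).
\end{equation}

\emph{Step 2. Rearrangement on spheres.} Fix $x\in\Sigma$. We use \eqref{cap}, then $\psi\geq0$ and $|z|\leq1$, and then Jensen's inequality for the concave function $\psi$:
\[
\int_{\R^n}K(z)\,|z|\,f_{|z|}(x)\dd z\leq\int_{\R^n}K(z)\,\psi\big(h_{|z|}(x)\big)\dd z\leq\psi\big(h_K(x)\big).
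\]
With \eqref{poho}, this gives
\begin{equation}\label{lower}
q\,\beta(t)\leq\fint_\Sigma\psi(h_K).
\end{equation}

\emph{Step 3. The curvature bound.} Let $k\coloneqq\min(2,n-1)$. We have
\[
\Big(\fint_\Sigma|\kappa|^k\Big)^{1/k}\geq\frac1R .
\]
For $n\geq3$ this is Theorem~\ref{thm2}, whose assumptions are provided by Theorem~\ref{thm:reg}. For $n=2$ it holds because $\Sigma$ is a nonempty finite union of smooth closed curves, so that $\int_\Sigma|\kappa|\geq2\pi$. By \eqref{EL2}, the number $\bar h\coloneqq(\fint_\Sigma|h_K|^k)^{1/k}$ lies in $[\alpha(t),1]$. By Lemma~\ref{lem:cap}, $\psi$ is even and $s\mapsto\psi(s^{1/k})$ is concave and nonincreasing on $[0,1]$. Jensen's inequality then yields
\[
\fint_\Sigma\psi(h_K)\leq\psi(\bar h)\leq\psi(\alpha(t))=\beta(t).
\]
Since $\beta(t)>0$ and $q>1$, this contradicts \eqref{lower}. \qed

\subsection{Two cases of equality}

For $s\in(0,1)$, let $P_s$ be the nonlocal perimeter with kernel $|z|^{-n-s}$.

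\begin{cor}\label{cor:frac}
Let $n\geq2$ and $s\in(0,1)$. Every $E\in\calS$ satisfies
\[
\frac{P_s(E)}{P_s(B_1)}\leq\Big(\frac{P(E)}{P(B_1)}\Big)^{\frac{n-s}{n-1}},
\]
with equality only for balls.
\end{cor}

\begin{proof}
Let $P(E)=P(B_R)$. Theorem~\ref{thm1} gives $P_s(E)\leq P_s(B_R)=R^{n-s}P_s(B_1)$. In case of equality, $L_r(E)=L_r(B_R)$ for almost every $r$. Taking $r>2R$ gives $|E|\geq|B_R|$, so $E$ is a ball by the equality case of the isoperimetric inequality.
\end{proof}

Dimension $3$ is borderline for Theorem~\ref{thmA}. Indeed, \eqref{ball} becomes
\begin{equation}\label{ball3}
L_r(B_R)=\frac r4P(B_R)-\frac{\pi r^3}{12}\qquad\text{for }r\leq2R,
\end{equation}
so for a compactly supported kernel and $\gamma=1$ all large balls have the same energy. Uniqueness then requires the following statement.

\begin{prp}\label{prp:eq3}
Let $n=3$, $E\in\calS$ and $P(E)=P(B_R)$. If $L_r(E)=L_r(B_R)$ for all $r$ in a subset of $(0,2R)$ of positive measure, then $E$ is a ball.
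\end{prp}

\begin{proof}
Let $S\subseteq(0,2R)$ be a compact set of positive measure on which equality holds. Let $K$ be the density proportional to the indicator function of $\{z:|z|\in S\}$, and let $\bar r\coloneqq\int|z|K(z)\dd z$. Define $\varphi$ by $\varphi(P(B_\rho))=L_K(B_\rho)$. By Theorem~\ref{thm1} and \eqref{ball}, Lemma~\ref{lem:EL} applies, and $\varphi'(P(E))=\bar r/4$ by \eqref{ball3}. Thus $\Sigma\coloneqq\partial E$ is a closed $C^2$ surface on which $h_K=\bar r\kappa/2$.

By Theorem~\ref{thm1}, the function $r\mapsto L_r(E)-L_r(B_R)$ is maximal at every point of $S$. Its derivative therefore vanishes almost everywhere on $S$. For almost every $r\in S$, \eqref{ballder}, Lemma~\ref{lem:basic}(i) and \eqref{cap} give
\[
\frac14\Big(1-\frac{r^2}{4R^2}\Big)=\fint_\Sigma f_r\leq\frac14\Big(1-\fint_\Sigma h_r^2\Big),
\]
that is, $(\fint_\Sigma h_r^2)^{1/2}\leq r/(2R)$. Minkowski's integral inequality yields $(\fint_\Sigma h_K^2)^{1/2}\leq\bar r/(2R)$, and hence $\int_\Sigma\kappa^2\leq4\pi$.

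We are now in the equality case of Willmore's inequality. For $C^2$ surfaces it can be read off the following identity of Simon \cite{Sim}. Fix $y\in\Sigma$ and let $X(x)\coloneqq(x-y)/|x-y|^2$, so that $\dvg_\Sigma X=2(X\cdot\nu)^2$. The divergence theorem on $\Sigma\setminus B_\delta(y)$ gives $\int_\Sigma(X\cdot\nu)^2=\int_\Sigma\kappa\,X\cdot\nu-\pi$ as $\delta\to0$. Therefore
\[
\int_\Sigma(\kappa-2X\cdot\nu)^2=\int_\Sigma\kappa^2-4\pi\leq0 .
\]
It follows that $\kappa(x)|x-y|^2=2(x-y)\cdot\nu(x)$ for all $x,y\in\Sigma$. Fixing $x$, we see that $\Sigma$ lies in a sphere or a plane. Being a closed surface, it is a sphere, and $E$ is a ball because $|E|<\infty$.
\end{proof}

\section{Minimality of the unit ball}\label{sec:min}

\subsection{Comparison at fixed volume}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $P(E)=P(B_R)$. Then $R\geq1$, with equality only if $E$ is a ball. For $r\geq2$ we have
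\begin{equation}\label{far}
L_r(E)\leq|E|=L_r(B_1).
\end{equation}
Now let $r<2$ and $\rho>1$, and put $t\coloneqq r/(2\rho)<r/2$. Then
\[
\alpha(t)=(n-1)\Kn\int_0^t(1-\tau^2)^{\frac{n-3}{2}}\dd\tau\leq(n-1)\Kn\,t\,\theta_n\Big(\frac r2\Big).
\]
For $n\geq3$ this holds because the integrand is at most $1$, and for $n=2$ because $\theta_2$ is increasing. The inequality is strict unless $n=3$. By \eqref{ballder}, it says that
\[
\partial_\rho L_r(B_\rho)\leq\frac{\Kn}{2}\,r\,\theta_n\Big(\frac r2\Big)\,\partial_\rho P(B_\rho).
\]
We integrate over $\rho\in(1,R)$ and use Theorem~\ref{thm1}. For $r<2$ this gives
\begin{equation}\label{near}
L_r(E)-L_r(B_1)\leq L_r(B_R)-L_r(B_1)\leq\frac{\Kn}{2}\,r\,\theta_n\Big(\frac r2\Big)\big(P(E)-P(B_1)\big).
\end{equation}
Inequality \eqref{fixedvol} follows from \eqref{PKL}, \eqref{far} and \eqref{near}.

Assume that $\Theta_K>0$ and that equality holds in \eqref{fixedvol}. Then both inequalities in \eqref{near} are equalities for a set of $r\in(0,2)$ of positive measure. If $n\neq3$, the second one forces $R=1$, so $E$ is a ball. If $n=3$, the first one and Proposition~\ref{prp:eq3} show that $E$ is a ball.
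\end{proof}

\subsection{Proofs of Theorem~\ref{thmA} and Corollary~\ref{corC}}

Theorem~\ref{thm3} has the following consequence:
\begin{equation}\label{crit}
\text{if }\Theta_K\leq1,\text{ then }B_1\text{ is the unique minimizer of }P-P_K\text{ among sets of volume }|B_1| .
\end{equation}
Indeed, if $E$ has this volume and is not a ball, then $P(E)>P(B_1)$. So \eqref{fixedvol} gives $P_K(E)-P_K(B_1)<P(E)-P(B_1)$, both when $\Theta_K=0$ and when $0<\Theta_K\leq1$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
For $K=\gamma G_\eps$, a change of variables gives
\[
\Theta_K=\gamma\,\Kn\int_{B_{2/\eps}}|z|\,G(z)\,\theta_n\Big(\frac{\eps|z|}{2}\Big)\dd z .
\]
If $n\geq3$, then $\Theta_K\leq\gamma\leq1$ by \ref{H2}, and \eqref{crit} proves (i).

If $n=2$, then $\mathbf{K}_{1,2}=2/\pi$ and $\Theta_K=\gamma\Theta(\eps)$, so \eqref{crit} proves the first statement of (ii). Since $\theta_2\leq\pi/2$ and $\theta_2(0^+)=1$, we have $\Theta(\eps)\leq\pi/2$, and $\Theta(\eps)\to1$ as $\eps\to0$ by dominated convergence. The Taylor coefficients of the even function $\theta_2$ are nonnegative, so $\theta_2(t)\leq1+(\frac\pi2-1)t^2\leq1+\frac47t^2$. Hence
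\begin{equation}\label{Thetabound}
\Theta(\eps)\leq1+\frac{\eps^2}{7}\cdot\frac2\pi\int_{B_{2/\eps}}|z|^3G(z)\dd z\leq1+\frac{M\eps^2}{7}.
\end{equation}
These three facts give the remaining statements of (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Let $W_R\coloneqq W\ind_{B_{2R}}$ and $K(z)\coloneqq\frac12R^{n+1}W_R(Rz)$. The assumption is exactly $\Theta_K\leq1$. For $F=RE$ with $|E|=|B_1|$, we bound $W$ from below by $W_R$ and obtain
\[
P(F)+\iint_{F\times F}W(x-y)\dd x\dd y\geq\|W_R\|_{L^1}|B_R|+R^{n-1}\big(P(E)-P_K(E)\big).
\]
Equality holds for $F=B_R$, and we conclude by \eqref{crit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

(i) By D\'avila's theorem \cite{Dav} and \ref{H2}, $P_{G_\eps}(E)\to P(E)$ as $\eps\to0$ for every $E\in\calS$. Fix $E\in\calS$ with $|E|=|B_1|$ which is not a ball. Then
\[
\calF_{\gamma,\eps}(E)-\calF_{\gamma,\eps}(B_1)\longrightarrow(1-\gamma)\big(P(E)-P(B_1)\big)<0 .
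\]

(ii) Let $n=2$ and $d_r(E)\coloneqq P(E)-\pi L_r(E)/r$. By Lemma~\ref{lem:basic}(ii), $0\leq d_r(E)\leq P(E)$. By \eqref{PKL} and \ref{H2},
\[
\calF_{1,\eps}(E)=\frac2\pi\int_{\R^2}|z|\,G(z)\,d_{\eps|z|}(E)\dd z .
\]
Expanding \eqref{ball} gives $d_r(B_\rho)=\pi r^2/(12\rho)+O(r^4)$ as $r\to0$.

The annulus $D\coloneqq B_{\sqrt{17}}\setminus B_4$ has area $\pi$. If $|z|<\sqrt{17}-4$, then $D\setminus(D+z)$ is the disjoint union of $B_{\sqrt{17}}\setminus(B_{\sqrt{17}}+z)$ and $(B_4+z)\setminus B_4$. Hence $d_r(D)=d_r(B_4)+d_r(B_{\sqrt{17}})$ for small $r$. The functions $d_r(D)/r^2$ and $d_r(B_1)/r^2$ are thus bounded on $(0,\infty)$, and dominated convergence gives
\[
\lim_{\eps\to0}\frac{\calF_{1,\eps}(D)-\calF_{1,\eps}(B_1)}{\eps^2}=\frac{\pi M}{12}\Big(\frac14+\frac1{\sqrt{17}}-1\Big)<-\frac{\pi M}{24}.
\]
Choose $\eps_1(G)$ so that the quotient is less than $-\pi M/24$ for $\eps<\eps_1$. We have $P(D)-P(B_1)<16\pi$ and $\calF_{\gamma,\eps}=(1-\gamma)P+\gamma\calF_{1,\eps}$. For $\eps<\eps_1$ and $\gamma\in(0,1]$ it follows that
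\[
\calF_{\gamma,\eps}(D)-\calF_{\gamma,\eps}(B_1)<16\pi(1-\gamma)-\frac{\pi\gamma M\eps^2}{24}.
\]
The right-hand side is nonpositive when $M\eps^2\geq384(1-\gamma)/\gamma$. \qed

\appendix
\section{An elementary inequality for Section~\ref{sec:curv}}

\begin{lem}\label{lem:onevar}
Let $n\geq3$ and $c=(n-1)/(2n)$. For every $\kappa\in\R$,
\[
\int_{-1}^1\big(c(1-\kappa^2)+\tau\kappa\big)_+^{n-1}\dd\tau\leq\frac1n .
\]
\end{lem}

\begin{proof}
By symmetry we may assume $\kappa\geq0$. Set $a\coloneqq(n-1)/(2n-1)$ and $\kappa_0\coloneqq a/(2n)$, so that $c+\kappa_0=a$. The first two terms of the binomial expansion give
\begin{equation}\label{binom}
a^{-(n-1)}=\Big(2+\frac1{n-1}\Big)^{n-1}\geq3\cdot2^{n-2}\geq2n .
\end{equation}
If $\kappa\leq\kappa_0$, the integrand is at most $a^{n-1}$, and \eqref{binom} proves the lemma.

If $\kappa\geq\kappa_0$, the integral is at most $\big(c(1-\kappa^2)+\kappa\big)_+^n/(n\kappa)$. It is therefore enough to show that
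\[
d(\kappa)\coloneqq\kappa^{1/n}-\kappa-c(1-\kappa^2)\geq0\qquad\text{on }[\kappa_0,\infty).
\]
By \eqref{binom} we have $a^n\leq\kappa_0$, so $d(\kappa_0)\geq\kappa_0^{1/n}-a\geq0$. Moreover $d(1)=d'(1)=0$, and
\[
d''(\kappa)=\frac{n-1}{n}\Big(1-\frac1n\,\kappa^{\frac1n-2}\Big)
\]
is increasing and vanishes at a point $\kappa_1\in(0,1)$. On $[\kappa_1,\infty)$ the function $d$ is convex and has a double zero, so it is nonnegative. If $\kappa_0<\kappa_1$, then $d$ is concave on $[\kappa_0,\kappa_1]$ and nonnegative at both endpoints, so it is nonnegative there too.
\end{proof}

\end{document}
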